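\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Cv}{\mathsf C}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Tk}{T_{\mathrm{kin}}}
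\newcommand{\nin}{n_{\mathrm{in}}}
\newcommand{\be}{\bar\epsilon}
\newcommand{\cum}{\operatorname{cum}}

\title[The wave kinetic equation at the kinetic time]{Derivation of the $\beta$-FPUT Wave Kinetic Equation at the Kinetic Time for the Umklapp Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quartic potential of the $\beta$-Fermi--Pasta--Ulam--Tsingou (FPUT) chain is the sum of a normal part, whose resonances are all trivial, and an umklapp part, which carries every collision of the wave kinetic equation. Keeping the second part gives the nearest-neighbour Hamiltonian $\sum_j\frac12(p_j^2+r_j^2)+\frac\beta8(r_j^4-p_j^4)$. We prove that the spectrum of this chain converges to the solution of the nonlinear kinetic equation of the $\beta$-FPUT system on a time interval $[0,\delta\Tk]$, with $\delta>0$ fixed. The result holds for Gaussian data with any continuous spectrum and for $\beta=N^{-\gamma}$, $0<\gamma<\frac12$. Earlier results for FPUT systems give the first Taylor term of the kinetic solution up to time $\Tk^{2/3}$. The main step is to show that the nonlinearity is a rough path of bounded multilinear maps on a space of Lipschitz random fields, which removes the need to estimate diagrams of growing order. The full $\beta$-FPUT chain, with its normal part, is not covered.
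\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The $\beta$-FPUT model}
The $\beta$-FPUT chain \cite{FPU} is a ring of $N$ unit masses with momenta $p_j$, bond extensions $r_j$ and Hamiltonian
\[
H=\sum_{j\in\Z/N\Z}\Big(\frac12p_j^2+\frac12r_j^2+\frac\beta4r_j^4\Big).
\]
Kinetic theory predicts that, for small $\beta$ and large $N$, the energy spectrum changes on the time scale $\beta^{-2}$ and follows a \emph{wave kinetic equation} (WKE). The aim of this paper is to derive that equation on that time scale, from the part of the interaction which produces it.

\subsubsection{Normal modes}
Put $L=2N$ and interlace the variables as $w_{2j}=p_j$, $w_{2j+1}=r_j$. The equations of motion become
\begin{equation}\label{eq:ham}
\dot w_x=\partial_{w_{x+1}}H-\partial_{w_{x-1}}H,\qquad x\in\Z/L\Z.
\end{equation}
For $\theta\in\Lambda:=\frac{2\pi}L\Z/2\pi\Z$ let $\hat w(\theta)=L^{-1/2}\sum_xw_xe^{-ix\theta}$ and $\omega(\theta)=2\sin\theta$. The modes $\theta=0,\pi$ are conserved, and we set them to zero. The others are written as
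\[
\hat w(t,\theta)=|\omega(\theta)|^{1/2}e^{i\omega(\theta)t}\,b(t,\theta),\qquad b(t,-\theta)=\overline{b(t,\theta)}.
\]
For $k\in N^{-1}\Z\cap(0,1)$ put $b_k=b(\pi k)$ and $\omega_k=2\sin\pi k$. The harmonic energy is $\sum_k\omega_k|b_k|^2$. Up to phases and the relabelling $k\mapsto1-k$, the $b_k$ are the normal modes used in \cite{Wu,VW}.

\subsubsection{The umklapp chain}
The anharmonic energy splits as
\begin{equation}\label{eq:split}
\frac\beta4\sum_jr_j^4=\frac\beta8\sum_xw_x^4-\frac\beta8\sum_x(-1)^xw_x^4 .
\end{equation}
The first sum couples frequencies with $\theta_0+\dots+\theta_3=0$. These are the \emph{normal} processes. For them
\[
\sum_i\omega(\theta_i)=8\sin\frac{\theta_1+\theta_2}2\sin\frac{\theta_2+\theta_3}2\sin\frac{\theta_3+\theta_1}2,
\]
so their resonances are trivial and contribute nothing to the collision integral. The second sum couples frequencies with $\theta_0+\dots+\theta_3=\pi$. These are the \emph{umklapp} processes. We keep all of them, resonant or not, and study \eqref{eq:ham} with
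\begin{equation}\label{eq:U}\tag{U-FPUT}
H=\sum_{j\in\Z/N\Z}\Big(\frac12p_j^2+\frac12r_j^2+\frac\beta8\big(r_j^4-p_j^4\big)\Big).
\end{equation}
This is again a translation invariant chain with nearest-neighbour coupling. Its kinetic energy is the relativistic one expanded to fourth order, with speed of light $\beta^{-1/2}$. The discarded term in \eqref{eq:split} is the quartic term of Hirota's integrable self-dual network \cite{Hirota}.

\subsubsection{The initial data}
Given a continuous function $\nin:[0,1]\to[0,\infty)$, we take
\begin{equation}\label{eq:dat}\tag{DAT}
b_k(0)=\sqrt{\nin(k)}\,\eta_k,
\end{equation}
with independent standard complex Gaussians $\eta_k$.

\subsubsection{The wave kinetic equation}
The kinetic time is $\Tk=(4\pi\beta^2)^{-1}$, and the WKE of the $\beta$-FPUT system \cite{LS08,GLM,VW} is
\begin{equation}\label{eq:wke}\tag{WKE}
\partial_\tau n=\K(n),\qquad n(0)=\nin,
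\end{equation}
where
\begin{multline*}
\K(n)(k)=\frac9{16}\int\omega_k\omega_{k_1}\omega_{k_2}\omega_{k_3}\big(n_1n_2n_3-nn_2n_3+nn_1n_3-nn_1n_2\big)\\
\times\boldsymbol\delta(\omega_{k_1}-\omega_{k_2}+\omega_{k_3}-\omega_k)\,dk_1dk_2 .
\end{multline*}
Here $n=n(k)$, $n_i=n(k_i)$, $k_i\in(0,1)$, and $k_1-k_2+k_3-k=\pm1$. On the remaining branch $k_1-k_2+k_3=k$ the bracket vanishes at every resonance.

\subsection{Statement of the main result}
We extend functions of $k\in N^{-1}\Z$ to step functions.

\begin{theorem}\label{thm:main}
Let $0<\gamma<\frac12$ and let $\nin\ge0$ be continuous on $[0,1]$. There is $\delta>0$, depending only on $\|\nin\|_\infty$, such that \eqref{eq:wke} has a unique solution $n\in C^1([0,\delta];L^\infty)$ and the following holds for \eqref{eq:U} with $\beta=N^{-\gamma}$ and data \eqref{eq:dat}.
\begin{enumerate}[(i)]
\item For large $N$ there is an event $\mathcal E$ of probability at least $1-e^{-(\log N)^3}$ on which the solution exists on $[0,\delta\Tk]$ and satisfies $\max_x|w_x(t)|\le(\log N)^3$.
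\item The spectrum $\E[\mathbf 1_{\mathcal E}|b_k(t)|^2]$ is bounded uniformly in $N$, $k$ and $t\le\delta\Tk$, and
\[
\lim_{N\to\infty}\ \sup_{0\le t\le\delta\Tk}\int_0^1\Big|\E\big[\mathbf 1_{\mathcal E}|b_k(t)|^2\big]-n\Big(\frac t{\Tk},k\Big)\Big|\,dk=0 .
\]
\item For $\tau\in[0,\delta]$ and continuous $\phi$, the average $N^{-1}\sum_k\phi(k)|b_k(\tau\Tk)|^2$ converges in probability to $\int_0^1\phi(k)n(\tau,k)\,dk$.
\end{enumerate}
\end{theorem}

\begin{remark}
The condition $\gamma<\frac12$ says that $\Tk\ll N$. The Hamiltonian \eqref{eq:U} is not bounded below. By (i), the theorem also holds for every confining Hamiltonian that agrees with it where $\max_x|w_x|\le2(\log N)^3$.
\end{remark}

\begin{remark}
The limit equation is exactly that of the $\beta$-FPUT system, but the microscopic model is reduced. The reduction differs from the one in \cite{Wu}, which keeps the normal processes of type $2\leftrightarrow2$. Theorem \ref{thm:main} therefore does not contain the theorems of \cite{Wu,VW}, and for their models the kinetic time remains open.
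\end{remark}

\subsection{Background literature}
\subsubsection{Kinetic theory of the FPUT chain}
The phonon Boltzmann equation and the distinction between normal and umklapp processes are due to Peierls \cite{Peierls}. Lukkarinen and Spohn \cite{LS08} described the resonant manifold of the $\beta$-FPUT chain and analysed the linearized equation. Germain, La and Menegaki \cite{GLM} proved local well-posedness of \eqref{eq:wke} and stability of its nonsingular equilibria. Their review \cite{GLMrev} surveys the field.

\subsubsection{Derivations of wave kinetic equations}
For the cubic Schr\"odinger equation, sub-kinetic times were reached in \cite{BGHS,CG,DH21}. Deng and Hani then reached a fixed multiple of $\Tk$ in dimension $d\ge3$ \cite{DH23,DHfull}, and later the whole lifespan of the kinetic solution \cite{DHlong}. In one dimension their diagrammatic estimates break down before $\Tk$ \cite{Vas,DIP}. Vassilev \cite{Vas} reached $\Tk^{5/8}$ for the MMT model, and Wu \cite{Wu} reached the same exponent for a reduced $\beta$-FPUT system. Vassilev and Wu \cite{VW}, building on \cite{DIP}, reached $\Tk^{2/3}$ for the full $\beta$-FPUT system. These one-dimensional results verify the first-order term $\nin+(t/\Tk)\K(\nin)$, at times when it is $\nin+o(1)$. We know of no earlier derivation of a nonlinear WKE on the kinetic time scale for a deterministic chain.

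\subsection{Overview of the proof}
We measure a random field by the operator norm of its derivative with respect to the Gaussian data.
\begin{enumerate}
\item The time integral of the interaction is a tensor with four legs. For the umklapp interaction, all ways of viewing it as an operator give a norm $O(\beta\sqrt t)$, with no logarithmic loss (Section \ref{sec:count}).
\item Pisier's inequality \cite{Pisier}, iterated as by Adamczak and Wolff \cite{AW}, replaces Lipschitz fields by independent Gaussians. This reduces the Jacobian of the nonlinearity to explicit matrix chaoses. The usual bounds for these \cite{HP,DNY,BLNvH} lose powers of $\log N$, which would stop the argument before $\Tk$. Lemma \ref{lem:chaos} removes the loss. It is in the spirit of \cite{BBvH,BLNvH}, but the small parameter is different.
\item It follows that the first two iterated integrals of the nonlinearity are bounded multilinear maps on Lipschitz fields. Davie's argument \cite{Davie} for rough differential equations \cite{Lyons} then gives geometric bounds on all Picard iterates (Section \ref{sec:iter}). Operator-valued rough paths were introduced for dispersive equations by Gubinelli \cite{Gub}.
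\item To identify the limit, we only need diagrams of fixed order, and no rate (Section \ref{sec:mol}). We bound them by orienting their lines, as in \cite{MS}. The surviving diagrams are analogues of the regular couples of \cite{DH23}.
\end{enumerate}

\subsection{Future horizons}
For the normal part of \eqref{eq:split}, one of the operator norms in step (1) has size $\beta t$. This is the forward scattering behind the irregular chains of \cite{DH23,Wu}, and it is the obstacle to treating the full chain by our method. A second problem is to pass from $[0,\delta]$ to the whole lifespan of \eqref{eq:wke}.

\section{Preparations and Main Tools}\label{sec:prep}

Let $T=\delta\Tk$, $\tau_0=\beta^2T$ and $M=\lceil40\log N\rceil$, and let $q$ be the least even integer above $(\log N)^4$. Note that $T/L\to0$. The constants $c,C>0$ and those in $\lesssim$ are absolute unless indicated, and $N$ is large in terms of all fixed parameters. We write $\langle x\rangle=1+|x|$. For an interval $I\subset[0,T]$, put
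\[
\epsilon_I=\beta|I|^{1/2},\qquad \be_I=\tau_0^{1/2}(|I|/T)^{2/5}.
\]
Functions on $\Lambda$ are identified with step functions on the circle with normalized measure.

\subsection{Tensors and the interaction}
Let $\Hs$ be the real space $\ell^2(\Z/L\Z)$. A \emph{tensor} $K$ is a multilinear form on $\Hs$, and its arguments are its \emph{legs}. Dividing the legs into nonempty sets of inputs and outputs turns $K$ into an operator, called a \emph{flattening}. Let $\|K\|_*$ be the largest norm of a flattening. If $K$ has four legs, $\|K\|_\od$ and $\|K\|_\ev$ are the largest norms over the divisions $1|3$ and $2|2$. Then $\|K\|_\HS\le\sqrt L\|K\|_\od$.

Suppose two tensors are joined along some legs. If we \emph{orient} these legs as outputs of the first tensor and inputs of the second, a flattening of the result is bounded by the product of the two corresponding flattening norms.

A \emph{multiplier} is an operator on $\Hs$ that commutes with the shift by two sites. It has a diagonal symbol, and an antidiagonal symbol which couples $\theta$ to $\theta+\pi$. Its $L^p$ norm is the sum of the $L^p$ norms of the two symbols. Let $U_t$ and $\Sc$ have the diagonal symbols $|\omega|^{1/2}e^{i\omega t}$ and $-i\varsigma$, where $\varsigma=\operatorname{sgn}\omega$. The \emph{vertex} is the symmetric tensor
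\[
V_t(f_0,\dots,f_3)=\frac\beta2\sum_x(-1)^x\prod_{i=0}^3(U_tf_i)_x,\qquad V_I=\int_IV_t\,dt .
\]
Clearly $\|V_t\|_*\lesssim\beta$. With $\omega_i=\omega(\theta_i)$, the Fourier kernel of $V_I$ is
\[
\frac\beta{2L}\mathbf 1_{\theta_0+\dots+\theta_3=\pi}\,\Pi^{1/2}E_I(\Omega),\qquad
\Pi=\prod_i|\omega_i|,\quad\Omega=\sum_i\omega_i,\quad E_I(\Omega)=\int_Ie^{i\Omega t}dt .
\]
Put $\Nc_t(f_1,f_2,f_3)=\Sc V_t(\cdot,f_1,f_2,f_3)$. Then $w=U_tb$ solves \eqref{eq:U} exactly when
\begin{equation}\label{eq:b}
\dot b=\Nc_t(b,b,b).
\end{equation}
For $I=[s,s']$ we define
\[
\Nc_I=\int_I\Nc_t\,dt,\qquad
\Mc_I(f_1,\dots,f_5)=\int_I\Nc_t\big(f_1,f_2,\Nc_{[s,t]}(f_3,f_4,f_5)\big)\,dt .
\]
We write $\Nc_I(f)$ and $\Mc_I(f)$ when all arguments equal $f$. The two vertices of $\Mc_I$ are called \emph{upper} (later) and \emph{lower} (earlier). Let $\Dc_j$ be the partition of $I$ into $2^j$ equal intervals $Q$. Let $Q^-$ and $Q^+$ be the left and right halves of $Q$, of length $\ell=2^{-j-1}|I|$. Tiling the time triangle by squares gives
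\begin{equation}\label{eq:whit}
\Mc_I(f_1,\dots,f_5)=\sum_{j\ge0}\sum_{Q\in\Dc_j}\Nc_{Q^+}\big(f_1,f_2,\Nc_{Q^-}(f_3,f_4,f_5)\big).
\end{equation}
We call $j$ the \emph{generation}.

\subsection{Lipschitz fields}
Let $g,g'$ be independent standard Gaussian vectors in $\Hs$. A \emph{field} is an odd polynomial map $(g,g')\mapsto f\in\Hs$, of degree $O(\log N)$, that commutes with the shift by two sites. The data are the field $b_0$ obtained by applying the symbol $\nin(|\theta|/\pi)^{1/2}$, set to zero at $0$ and $\pi$, to $g$.

For $0\le m\le2M$ let $\pi_m=\exp(-q+m\log^2N)$, so that $\pi_m\le e^{-q/2}$. For a random variable $Y$ in a normed space define
\[
\|Y\|_{[m]}=\sup_{\PP(E)=\pi_m}\E\big[\|Y\|\,\big|\,E\big]=\inf_{a}\Big(a+\pi_m^{-1}\E(\|Y\|-a)_+\Big).
\]
This is a norm, it decreases with $m$, and
\begin{equation}\label{eq:tail}
\|Y\|_{L^1}\le\|Y\|_{[m]}\le e\|Y\|_{L^q},\qquad\PP\big(\|Y\|>\|Y\|_{[m]}\big)\le\pi_m .
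\end{equation}
For a field we put $|f|_m=\|Df\|_{[m]}$, where the derivative carries the operator norm.

\begin{lemma}\label{lem:prod}
Let $Y,Z$ be polynomials of degree $O(\log N)$ in Gaussian variables, with values in normed spaces. Then
\[
\big\|\|Y\|\|Z\|\big\|_{[m+1]}\le2\|Y\|_{[m]}\|Z\|_{[m+1]},\qquad
\big\|\|Y\|\|Z\|\big\|_{L^2}\le2\|Y\|_{[m]}\|Z\|_{L^2}.
\]
\end{lemma}
\begin{proof}
A vector-valued polynomial of degree $d$ satisfies $\|Y\|_{L^q}\le(Cq)^d\|Y\|_{L^1}$ \cite{CW}. Here $(Cq)^d=e^{o(\log^2N)}$. Off the event $\|Y\|>\|Y\|_{[m]}$, both inequalities hold with constant $1$. By H\"older's inequality, this event contributes to the first norm at most
\[
\pi_{m+1}^{-1}\pi_m^{1-2/q}\|Y\|_{L^q}\|Z\|_{L^q}=o(1)\|Y\|_{L^1}\|Z\|_{L^1}.
\]
The second inequality is proved in the same way.
\end{proof}

The covariance $\Cv(f,f')=\E f\otimes f'$ of two fields is a multiplier. By the Gaussian Poincar\'e inequality and the Cauchy--Schwarz inequality,
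\begin{equation}\label{eq:cov}
\|\Cv(f,f')\|\lesssim|f|_m|f'|_m,\qquad\|\Cv(f,f')\|_{L^1}\lesssim L^{-1}\|f\|_{L^2}\|f'\|_{L^2}.
\end{equation}
In the second bound $\|f\|_{L^2}^2=\E\|f\|^2$.

\begin{lemma}[Decoupling]\label{lem:dec}
Let $P$ be a $d$-linear map from $\Hs$ to a normed space, $d\le4$, and let $|f_i|_m\le1$. For $S\subset\{1,\dots,d\}$, define $P_S$ by placing new independent standard Gaussian vectors in the legs in $S$, placing $f_i$ in the other legs, and averaging over $(g,g')$. Then
\[
\|P(f_1,\dots,f_d)-\E P(f_1,\dots,f_d)\|\lesssim\sum_{S\ne\emptyset}\|P_S\|
\]
in each of the norms $[m+1]$ and $L^2$. Also $P_S=0$ when $d-|S|$ is odd.
\end{lemma}
\begin{proof}
Pisier's inequality \cite[Theorem 2.2]{Pisier} states that $\E\Phi(F-\E F)\le\E\Phi(\frac\pi2DF\,\tilde g)$ for convex $\Phi$ and a smooth vector-valued function $F$ of a Gaussian vector, with $\tilde g$ an independent copy of that vector. Both of our norms respect such inequalities. So it suffices to bound the terms $P(\dots,Df_i\,\tilde g,\dots)$.

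Given $(g,g')$, the vector $Df_i\,\tilde g$ is Gaussian with covariance at most $\|Df_i\|^2$. Replacing it by $\|Df_i\|\,g^{(i)}$, with $g^{(i)}$ standard, can only increase convex expectations. Lemma \ref{lem:prod} removes the factor $\|Df_i\|$. Now condition on $g^{(i)}$, split off the mean, and repeat with the remaining legs. The last claim holds because fields are odd.
\end{proof}

In particular, for any matrix $B$,
\begin{equation}\label{eq:var}
\operatorname{Var}\langle f_1,Bf_2\rangle\lesssim\|B\|_\HS^2|f_1|_m^2|f_2|_m^2 .
\end{equation}

\begin{lemma}\label{lem:cum}
Let $|f_i|_m\le1$. For a tensor $K$ with four legs, let $\cum(K)$ be $\E K(f_1,\dots,f_4)$ minus its three Wick pairings. Then
\[
|\cum(B\otimes B')|\lesssim\|B\|_\HS\|B'\|_\HS,\qquad|\cum(K)|\lesssim\sqrt L\,\|K\|_\HS .
\]
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:cov} and \eqref{eq:var}. For the second, let $\Gamma=\int_0^\infty e^{-t}\mathsf P_tDf_1\,dt$, where $\mathsf P_t$ is the Ornstein--Uhlenbeck semigroup. Put $\Gamma_i=\Gamma Df_i^{\mathsf T}$, so that $\E\Gamma_i=\Cv(f_1,f_i)$. Let $K_i$ be the matrix obtained by contracting $K$ with the two fields other than $f_1$ and $f_i$. Gaussian integration by parts gives $\E K(f_1,\dots,f_4)=\sum_{i=2}^4\E\langle\Gamma_i,K_i\rangle$. Hence $\cum(K)=\sum_i\E\langle\Gamma_i,K_i-\E K_i\rangle$. Now use $\E\|\Gamma_i\|_\HS^2\lesssim L$ and \eqref{eq:var}.
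\end{proof}

\subsection{Matrix chaos}
\begin{lemma}\label{lem:chaos}
Let $K$ have $d+2\le6$ legs. Let $X$ be the random matrix obtained by placing independent standard Gaussian vectors in $d$ of them. In operator norm, $\|X\|_{L^q}\lesssim q^{d/2}\|K\|_*$. If $d=2$, then also
\[
\|X\|_{L^q}\lesssim\|K\|_*+q\big(\|K\|_\od\|K\|_\ev\big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Represent each Gaussian variable as the sum of a creation and an annihilation operator on bosonic Fock space. The moment $\E\operatorname{tr}(X^*X)^{q/2}$ involves only states with at most $q$ particles of each of the $d$ kinds. Since $L^{1/q}\le e$, it suffices to bound $X$ on these states. Each choice of creation or annihilation in the $d$ legs gives an operator of norm at most $q^{d/2}$ times a flattening norm of $K$. This proves the first bound.

Let $d=2$, $\alpha=\|K\|_\od$ and $\mu=\|K\|_\ev$. Write $K_{ab}$ for the matrix coefficients and $A_a,B_b$ for the annihilation operators. After taking adjoints, it suffices to consider
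\[
Y_1=\sum K_{ab}A_a^*B_b^*,\qquad Y_2=\sum K_{ab}A_a^*B_b .
\]
Normal ordering of $Y_i^*Y_i$ produces three kinds of terms.

The first is the constant $\sum K_{ab}^*K_{ab}$, of norm at most $\alpha^2$.

The second is a sum over at most $q^2$ pairs of particles. Each summand consists of two copies of $K$ joined along one leg. One copy has one free input and two free outputs, and the other has two free inputs and one free output. The two orientations of the joining leg make both copies odd or both even. So the sum has norm at most $q^2\min(\alpha,\mu)^2\le q^2\alpha\mu$.

The third has the form $\sum_{l\le q}R^{(l)}$, where $R^{(l)}$ acts on the matrix index and the $l$th particle. The tensor $R$ is self-adjoint and consists of two copies of $K$ joined along two legs. We have $\|R\|\le\alpha^2$ for $Y_1$ and $\|R\|\le\mu^2$ for $Y_2$. In both cases $\|R\|_\od\le\alpha\mu$. For $l\ne l'$, the product $R^{(l)}R^{(l')}$ consists of two copies of $R$ joined along the matrix index. Reversing the natural orientation of this leg makes both copies odd, so $\|R^{(l)}R^{(l')}\|\le(\alpha\mu)^2$. The Cotlar--Stein lemma gives $\|\sum_lR^{(l)}\|\le\|R\|+q\alpha\mu$.
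\end{proof}

\section{Main Estimates}\label{sec:main}

The central estimate of the paper is the following.

\begin{proposition}[Bounds on the nonlinearity]\label{prop:key}
For $I\subset[0,T]$, $m<2M$ and any fields $f_i$,
\[
|\Nc_I(f_1,f_2,f_3)|_{m+1}\lesssim\be_I\prod_{i=1}^3|f_i|_m,\qquad
|\Mc_I(f_1,\dots,f_5)|_{m+1}\lesssim\be_I^2\prod_{i=1}^5|f_i|_m .
\]
\end{proposition}

Define the iterates of \eqref{eq:b} and of its linearization as follows. The field $b_0$ is the data, $Z_0$ is the identity matrix, and for $m\ge1$
\[
b_m(t)=\sum\int_0^t\Nc_{t'}(b_{m_1},b_{m_2},b_{m_3})\,dt',\qquad
Z_m(t)=3\sum\int_0^t\Nc_{t'}(b_{m_1},b_{m_2},Z_{m_3}\,\cdot\,)\,dt' .
\]
The sums run over $m_1+m_2+m_3=m-1$. Put $u=\sum_{m\le M}b_m$ and $K_0=1+\|\nin\|_\infty^{1/2}$.

\begin{proposition}[Bounds on the iterates]\label{prop:iter}
If $\tau_0$ is small in terms of $K_0$, then for $t\le T$ and $1\le m\le M$,
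\[
|b_m(t)|_m\le2^{-m-2},\qquad\|Z_m(t)\|_{[m]}\le2^{-m-2}.
\]
For $I=[s,s']\subset[0,T]$,
\begin{equation}\label{eq:step}
u(s')=u(s)+\Nc_I(u(s))+3\Mc_I(u(s))+R_I,\qquad|R_I|_{M+1}\lesssim_{K_0}\be_I^3+N^{-20}.
\end{equation}
For $m\le M$, the part of $R_I$ of degree $2m+1$ satisfies $|R_{I,m}|_m\lesssim_{K_0}\be_I^3$.
\end{proposition}

From now on $\delta=4\pi\tau_0$ is chosen as in this proposition.

\begin{proposition}[The remainder]\label{prop:rem}
There is an event $\mathcal E$ as in Theorem \ref{thm:main}(i) on which $\sup_{t\le T}\|b(t)-u(t)\|\le N^{-18}$.
\end{proposition}

Section \ref{sec:count} estimates a single vertex. Section \ref{sec:iter} proves Propositions \ref{prop:key} and \ref{prop:iter}, and Section \ref{sec:mol} computes limits of covariances. Section \ref{sec:rem} proves Proposition \ref{prop:rem}, and Section \ref{sec:proof} concludes.

\section{Counting Estimates}\label{sec:count}

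Let $0<\ell\le L$ and $G_\ell(\Omega)=(\ell^{-1}+i\Omega)^{-1}$. Then $|E_I|\lesssim|G_{|I|}|$. Moving the frequencies by $O(1/L)$ changes $|G_\ell|$ by a bounded factor, and changes $G_\ell$ by $O(L^{-1}|G_\ell|^2)$. We use this to compare sums with integrals.

Fix $\theta_0,\theta_1$ and let $\theta_3=\pi-\theta_0-\theta_1-\theta_2$. Then $\Omega=2A+2B\cos(\theta_2-\varphi)$, where
\[
A=\sin\theta_0+\sin\theta_1,\qquad B=2\cos\frac{\theta_0+\theta_1}2,\qquad\varphi=\frac{\pi-\theta_0-\theta_1}2 .
\]
The discriminant, which already appears in \cite{LS08}, is
\[
\Delta(\theta_0,\theta_1)=B^2-A^2=(\cos\theta_0+\cos\theta_1)^2-4\sin\theta_0\sin\theta_1 .
\]
As a function of $\theta_1$, it is a trigonometric polynomial with top term $\frac12\cos2\theta_1$. Factoring it gives
\begin{equation}\label{eq:sub}
|\{\theta_1:|\Delta|\le\rho\}|\lesssim\rho^{1/4}.
\end{equation}
A pair $(\theta_2,\theta_3)$ is \emph{$\rho$-parallel} if $|\cos\theta_2-\cos\theta_3|\le\rho$, and \emph{$\rho$-transversal} otherwise. Since $(\cos\theta_2-\cos\theta_3)^2=B^2-(\Omega/2-A)^2$,
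\begin{equation}\label{eq:par}
|\Delta|\lesssim\rho^2+|\Omega|\quad\text{for a $\rho$-parallel pair.}
\end{equation}
Let $z=A-i/(2\ell)$, and let $\zeta$ be the root of $B(\zeta+\zeta^{-1})=-2z$ in the unit disc. For a suitable branch of the square root,
\begin{equation}\label{eq:poisson}
G_\ell(\Omega)=\frac1{2i\sqrt{z^2-B^2}}\sum_{n\in\Z}\zeta^{|n|}e^{in(\theta_2-\varphi)},\qquad|z^2-B^2|\ge|\Delta| .
\end{equation}
Since $|G_\ell|^2=\ell\operatorname{Re}G_\ell$, it follows that
\begin{equation}\label{eq:G2}
\int|G_\ell(\Omega)|^2d\theta_2\lesssim\ell\,|\Delta|^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:kappa}
The function $\kappa(x,y)=|\sin x|^{1/2}|\Delta(x,y)|^{-1/2}$ is bounded in $L^{3/2}_y$, uniformly in $x$.
\end{lemma}
\begin{proof}
We may assume $0<x<\pi$. It suffices to show that $\{y:|\Delta|\le\lambda\sin x\}$ has measure $O(\lambda\log(2/\lambda))$ for $\lambda\le1$. If $\sin y\le0$, then $\Delta\ge4\sin x|\sin y|$, which is enough. On $(0,\pi)$ write $\Delta=4\sin x\sin y\,(h-1)$, with $h=(\cos x+\cos y)^2/(4\sin x\sin y)$. Then
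\[
|(\log h)'|=\frac{1+\sin^2y+\cos x\cos y}{|\cos x+\cos y|\sin y}\ge\frac1{\sin y},
\]
and $\log h$ is monotone on each side of $y=\pi-x$. Where $\rho\le\sin y\le2\rho$ and $\rho\ge\lambda$, the condition on $\Delta$ forces $|\log h|\lesssim\lambda/\rho$. This leaves a set of measure $O(\lambda)$. Sum over dyadic $\rho$, and add the set $\sin y\le\lambda$.
\end{proof}

When $\Delta>0$, the equation $\Omega=0$ has two roots $\theta_2^\pm$. For $\sin\theta_0\ne0$ define the \emph{resonant measure} $d\mu=(2\pi)^{-2}\boldsymbol\delta(\Omega)\,d\theta_1d\theta_2$ by
\[
\int h\,d\mu=\frac1{(2\pi)^2}\int_{\Delta>0}\sum_\pm\frac{h(\theta_1,\theta_2^\pm)}{2\sqrt\Delta}\,d\theta_1 .
\]
Let $|\Phi(x)|\lesssim\langle x\rangle^{-2}$. By \eqref{eq:G2} and dominated convergence in $\theta_1$,
\begin{equation}\label{eq:approx}
(2\pi)^{-2}\,\ell\,\Phi(\ell\Omega)\,d\theta_1d\theta_2\rightharpoonup\Big(\int\Phi\Big)\,d\mu\qquad(\ell\to\infty).
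\end{equation}
So $\mu$ is symmetric in $\theta_1,\theta_2,\theta_3$, and each marginal of $|\omega_0|^{1/2}\mu$ has density $O(\kappa(\theta_0,\cdot))$.

\begin{lemma}[Three vector counting]\label{lem:three}
Uniformly in $\theta_0$,
\[
|\omega_0|^{1/2}L^{-2}\sum_{\theta_1,\theta_2}|G_\ell(\Omega)|^2|\phi(\theta_1)|\lesssim\ell\|\phi\|_{L^3}.
\]
If $\phi=1$, $\rho\le1$ and $\ell\le L\rho^2$, the part of this sum in which $(\theta_2,\theta_3)$ is $\rho$-parallel is $O(\rho^c\ell)$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eq:G2}, Lemma \ref{lem:kappa} and H\"older's inequality. For the second, if $\rho<1/L$ then $\ell\le\rho$ and $|G_\ell|^2\le\rho\ell$. Otherwise pass to integrals. Where $|\Omega|\le\rho^{1/4}$, \eqref{eq:par} and \eqref{eq:sub} confine $\theta_1$ to a set of measure $O(\rho^{1/16})$, and H\"older's inequality applies again. Elsewhere $|G_\ell|^2\le\ell\rho^{-1/4}$, and the parallel pairs have measure $O(\rho^{1/2})$.
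\end{proof}

Define $\Ac_I:\Hs\otimes\Hs\to L^2(I;\Hs)$ by $\Ac_I(f\otimes f')(t)=(U_tf)(U_tf')$, the product being pointwise. An even flattening of $V_I$ is $\frac\beta2\Ac_I^{\mathsf T}(-1)^x\Ac_I$. The operator $\Ac_I$ preserves the total frequency $\xi$ of the pair. We call $\xi$ \emph{central} if $|\cos\xi|\le\frac12$. This property is invariant under $\xi\mapsto\pi\pm\xi$.

\begin{lemma}[Two vector counting]\label{lem:two}
Let $|I|\le L$ and $\rho\le1$. On $\rho$-transversal pairs, $\|\Ac_I\|\lesssim\rho^{-1/2}$. On pairs of total frequency $\xi$, $\|\Ac_I\|\lesssim(|I|/|\sin(\xi/2)|)^{1/4}$.
\end{lemma}
\begin{proof}
Fix $\xi$, so that $\omega_0+\omega_1=4\sin(\xi/2)\cos(\theta_0-\xi/2)$. By the large sieve inequality, $\|\Ac_I\|^2$ is at most $C|I|/L$ times the largest number of admitted $\theta_0$ for which $\omega_0+\omega_1$ lies in one interval of length $1/|I|$. On transversal pairs the derivative of this function is at least $2\rho$, so the number is $O(1+L/(\rho|I|))$. In general it is $O(1+L(|I||\sin(\xi/2)|)^{-1/2})$.
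\end{proof}

Let $P_\ell$ be the projection onto the frequencies with $|\cos2\theta|\le2\ell^{-1/20}$. It commutes with all multipliers.

\begin{proposition}[Bounds on one vertex]\label{prop:vertex}
Let $I\subset[0,T]$ and $\ell=|I|$.
\begin{enumerate}[(i)]
\item $\|V_I\|_*\lesssim\min(\epsilon_I,\beta\ell)$.
\item If $\rho\le1$ and $\ell\le L\rho^2$, an odd flattening has norm $O(\rho^c\epsilon_I)$ when two of its three grouped legs are restricted to be $\rho$-parallel.
\item An odd flattening has norm $O(\langle\ell\rangle^{-c}\epsilon_I)$ when $P_\ell$ is applied to one of its three grouped legs.
\item An even flattening has norm $O(\langle\ell\rangle^{-c}\epsilon_I)$ on non-central total frequencies. The same holds when $1-P_\ell\otimes P_\ell$ is applied to one of its two pairs.
\end{enumerate}
Let $V_I''$ be $V_I$ with $P_\ell$ applied to all four legs, and let $V_I'=V_I-V_I''$. Then
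\begin{equation}\label{eq:Vsplit}
\|V_I'\|_\ev+\|V_I''\|_\od\lesssim\langle\ell\rangle^{-c}\epsilon_I .
\end{equation}
\end{proposition}
\begin{proof}
Since the four frequencies sum to $\pi$, the norm of an odd flattening is the supremum, over the frequency of the single leg, of the $\ell^2$ norm of the kernel. So Lemma \ref{lem:three} gives (ii), (iii) and the odd part of (i). On central frequencies, Lemma \ref{lem:two} bounds the even flattening by $C\beta\ell^{1/4}\ell^{1/4}$. It remains to prove (iv), and we may assume that $\ell$ is large.

Put $\rho=\ell^{-1/20}$. Fix $\xi$ and write $\theta_{0,1}=\xi/2\pm a$ and $\theta_{2,3}=(\pi-\xi)/2\pm a'$. Then
\[
\Omega=4\sin(\xi/2)\cos a+4\cos(\xi/2)\cos a' .
\]
Suppose first that $|\sin(\xi/2)|\le\rho$. Then $\Pi\lesssim|\cos^2a'-\sin^2(\xi/2)|\lesssim\rho^2+\Omega^2$ and $|\Delta|\gtrsim1$. By \eqref{eq:G2}, the Hilbert--Schmidt norm at this $\xi$ is $O(\beta(\rho^2\ell+1)^{1/2})$. The case $|\cos(\xi/2)|\le\rho$ is symmetric.

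For the other values of $\xi$, split both pairs into $\rho^2$-transversal and $\rho^2$-parallel parts. By Lemma \ref{lem:two}, a block containing a transversal pair has norm $O(\beta\rho^{-1}(\ell/\rho)^{1/4})=O(\beta\ell^{5/16})$. In the remaining block, $|\sin a|,|\sin a'|\le\rho/2$, so $|\Omega|\ge2|\cos\xi|-O(\rho^2)$. If $|\cos\xi|\ge\rho$, this block has Hilbert--Schmidt norm $O(\beta/\rho)$. If $|\cos\xi|<\rho$, then $\xi$ is central and $|\cos2\theta_i|\le2\rho$ for all four legs, so the block is absent in both cases of (iv).
\end{proof}

Time-ordered integrals produce principal values. The next lemma bounds them without any regularity assumption.

\begin{lemma}\label{lem:pv}
Let $F(\theta_0,\theta_1)=L^{-1}\sum_{\theta_2}\phi(\theta_2)G_\ell(\Omega)$. Uniformly in $\theta_0$,
\[
|\omega_0|^{1/2}L^{-1}\sum_{\theta_1}|F|\lesssim\|\phi\|_\infty^{9/10}\|\phi\|_{L^1}^{1/10}+\frac\ell L\|\phi\|_\infty .
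\]
The same holds with a factor $\omega_3$ inside the sum that defines $F$.
\end{lemma}
\begin{proof}
The last claim follows by expanding $\omega_3=2\sin(\theta_0+\theta_1+\theta_2)$. By Lemma \ref{lem:three}, replacing both sums by integrals costs $O(\ell L^{-1}\|\phi\|_\infty)$.

Where $\Delta<0$, we have $|F|\lesssim\min(|\Delta|^{-1/2}\|\phi\|_\infty,|\Delta|^{-1}\|\phi\|_{L^1})$. Hence
\[
|\omega_0|^{1/2}|F|\lesssim\kappa\,|\Delta|^{-1/20}\|\phi\|_\infty^{9/10}\|\phi\|_{L^1}^{1/10}.
\]
This is integrable, because $|\Delta|^{-1/20}\in L^3$ by \eqref{eq:sub}.

Where $\Delta>0$, write $\zeta=e^{i(x+iy)}$ with $y>0$. Then $\cos x\cosh y=-A/B=\cos x_0$, where we choose $x_0$ in the same half circle as $x$. For $y\le1$ this gives $|x-x_0|^2\lesssim|\cos x-\cos x_0|\lesssim y^2$. So $\zeta$ lies in a fixed nontangential region at $e^{ix_0}$. The roots are $\theta_2^\pm=\varphi\pm x_0$. By \eqref{eq:poisson},
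\[
|F|\lesssim\Delta^{-1/2}\big(\phi^*(\theta_2^+)+\phi^*(\theta_2^-)\big),
\]
where $\phi^*$ is the sum of the nontangential maximal functions of the analytic and antianalytic parts of $\phi$. The theorems of M.~Riesz and of Hardy and Littlewood give $\|\phi^*\|_{L^3}\lesssim\|\phi\|_{L^3}$ \cite{Garnett}. This region therefore contributes at most
\[
C|\omega_0|^{1/2}\int\phi^*(\theta_2)\,d\mu\lesssim\int\kappa(\theta_0,\theta_2)\phi^*(\theta_2)\,d\theta_2\lesssim\|\phi\|_{L^3}.\qedhere
\]
\end{proof}

\section{Bounds on the Iterates}\label{sec:iter}

\subsection{Tadpoles and dyadic sums}
A \emph{tadpole} $V_I[\phi]$ is the multiplier obtained by joining two legs of $V_I$ through a multiplier $\phi$. One of its two pairs of legs has total frequency $0$, and the other has total frequency $\pi$. If $\omega$ is the common value of $\omega(\theta)$ on the latter pair, then $\Omega=2\omega$ and $\Pi^{1/2}\le2|\omega|$. Since $|\omega E_I(2\omega)|\lesssim\min(|I|,1)$,
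\begin{equation}\label{eq:tad}
\|V_I[\phi]\|\lesssim\beta\min(|I|,1)\|\phi\|_{L^1}.
\end{equation}

\begin{lemma}\label{lem:dyad}
Fix $I\subset[0,T]$ and a generation $j$, and recall that $\ell=2^{-j-1}|I|$.
\begin{enumerate}[(i)]
\item Let $K=\sum_{Q\in\Dc_j}V_{Q^+}Y_Q$, where the matrices $Y_Q$ act on one fixed leg and $\|Y_Q\|\le y$. Then
\[
\|K\|_\od\lesssim2^{(1-c)j}\beta\sqrt\ell\,y,\qquad\|K\|_\ev\lesssim\big(2^{3j/4}+2^j\langle\ell\rangle^{-c}\big)\beta\sqrt\ell\,y .
\]
The same holds with $Q^-$ in place of $Q^+$.
\item The tensor with six legs formed by generation $j$ of \eqref{eq:whit} has norm $\|\cdot\|_*\lesssim2^{-cj}\epsilon_I^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
In an odd flattening of $K$, at least two of the three grouped legs do not carry $Y_Q$. We may assume that they are outputs. Split this pair with $\rho=2^{-j/2}$. By Proposition \ref{prop:vertex}(ii), the parallel part has norm $O(2^j\rho^c\beta\sqrt\ell\,y)$. The transversal part is the transpose of $\Ac_I$, acting on this pair, applied to an operator-valued function of $t\in I$ whose norm is $O(\beta y)$ at each time. By Lemma \ref{lem:two} it has norm $O(\rho^{-1/2}|I|^{1/2}\beta y)$. This proves the odd bound.

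In an even flattening, split according to the total frequency of the pair that does not carry $Y_Q$. On non-central frequencies, use Proposition \ref{prop:vertex}(iv) for each $Q$. On central frequencies, factor through $L^2(I;\Hs)$. One factor is $\Ac_I$, of norm $O(|I|^{1/4})$. The other is the column of the $2^j$ operators $\Ac_{Q^+}Y_Q$, of norm $O(2^{j/2}\ell^{1/4}y)$.

For (ii), fix a flattening. If one of the vertices has its three free legs on the same side, choose that vertex. Otherwise choose either one. Orient the joining leg so that the chosen vertex is odd. Its three grouped legs then include two free legs, and the other vertex has at least one input and one output. So the proof of the odd bound applies, with the other vertex in place of $Y_Q$ and $y=C\beta\sqrt\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:key}
Normalize $|f_i|_m\le1$. By the product rule and Lemma \ref{lem:prod}, it suffices to bound in $\|\cdot\|_{[m+1]}$ the random matrices obtained from $\Nc_I$ and $\Mc_I$ by leaving one argument free. Their output leg and free argument will be called the \emph{matrix legs}. We prove the bounds $C\vartheta\epsilon_I$ and $C\vartheta\epsilon_I^2$, where $\vartheta=1+q^C\langle|I|\rangle^{-c}$. This suffices, because $\epsilon_I=(|I|/T)^{1/10}\be_I$ and $\vartheta(|I|/T)^{1/10}\le2$. We apply Lemma \ref{lem:dec}, and estimate Gaussian terms in $L^q$ using \eqref{eq:tail}.

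\subsubsection*{Step 1: one vertex}
The mean of $\Nc_I(f_1,f_2,\cdot)$ is a tadpole, of norm $O(\epsilon_I)$. For the Gaussian term, apply Lemma \ref{lem:chaos} separately to $V_I'$ and $V_I''$. By \eqref{eq:Vsplit}, the result is $O(\vartheta\epsilon_I)$. This proves the bound for $\Nc_I$.

\subsubsection*{Step 2: four Gaussian legs in $\Mc_I$}
By Lemmas \ref{lem:dyad}(ii) and \ref{lem:chaos}, generation $j$ contributes $O(q^22^{-cj}\epsilon_I^2)$. The generations with $2^j\ge q^{C_0}$ therefore sum to $O(\epsilon_I^2)$, if $C_0$ is large.

Let $2^j<q^{C_0}$. The lower vertex has at least two Gaussian legs, and we condition on two of them. It then becomes a matrix $Y_Q$. By Step 1, $y=\max_Q\|Y_Q\|$ satisfies $\|y\|_{L^q}\lesssim2^{j/q}\vartheta\beta\sqrt\ell\lesssim\vartheta\beta\sqrt\ell$, after enlarging the constant in $\vartheta$. What remains is the chaos of degree two with tensor $K=\sum_QV_{Q^+}Y_Q$. Write $K=K'+K''$ according to $V_{Q^+}=V_{Q^+}'+V_{Q^+}''$. By \eqref{eq:Vsplit},
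\[
\|K'\|_\ev+\|K''\|_\od\lesssim2^j\langle\ell\rangle^{-c}\beta\sqrt\ell\,y .
\]
The other two norms of $K'$ and $K''$ follow from this and Lemma \ref{lem:dyad}(i). Lemma \ref{lem:chaos}, applied to $K'$ and $K''$, bounds this generation by $C(2^{-cj}+q^C\langle|I|\rangle^{-c})\vartheta\epsilon_I^2$. The sum over $j$ has the required form.

\subsubsection*{Step 3: two Gaussian legs}
Here two legs of $\Mc_I$ are joined through a covariance $\Cv$, with $\|\Cv\|\lesssim1$. This leaves a tensor $R$ with four legs. By Lemma \ref{lem:chaos}, it suffices to show that
\begin{equation}\label{eq:R}
\|R\|_\od\lesssim\langle|I|\rangle^{-c}\epsilon_I^2,\qquad\|R\|_\ev\lesssim\epsilon_I^2 .
\end{equation}
Suppose that the joined legs belong to the same vertex. That vertex becomes a matrix of norm $O(\beta\min(\ell,1))$, by \eqref{eq:tad}. Generation $j$ then has all norms $O(\min(\ell^{1/2},\ell^{-1/2})\epsilon_I^2)$. By Lemma \ref{lem:dyad}(i), its odd norms have an additional factor $2^{-cj}$. Summing over $j$ gives \eqref{eq:R}.

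Now suppose that the joined legs belong to different vertices. The vertices are then connected by two lines, carrying $\Cv$ and $\Sc$, and each has two free legs.

\emph{Odd flattenings.} The vertex with the single leg is odd, and the other is even. Insert $P_\ell\otimes P_\ell$ and its complement on the two connecting lines. Proposition \ref{prop:vertex} then bounds generation $j$ by $C\min(\ell,\langle\ell\rangle^{-c})\epsilon_I^2$. This is sufficient if $|I|\le1$, and for the generations with $\ell\ge|I|^{1/100}$.

For the other generations, split the two free legs of the even vertex with $\rho=2^{-j/2}$. As in Lemma \ref{lem:dyad}, the transversal part is $O(\rho^{-1/2}|I|^{1/2}\beta^2\sqrt\ell)=O(2^{-j/4}\epsilon_I^2)$. For the parallel part, note that the Fourier kernel is $O(2^j\ell^2\beta^2/L)$ and that the parallel pairs have density $O((\rho+1/L)^{1/2})$. So this part is $O(\ell(\rho+1/L)^{1/4}\epsilon_I^2)$. Since $2^{j+1}\ge|I|^{99/100}$, both bounds sum to $O(|I|^{-c}\epsilon_I^2)$.

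\emph{The even flattening that separates the vertices.} On non-central frequencies, generation $j$ is $O(\min(\ell,\langle\ell\rangle^{-c})\epsilon_I^2)$. On central frequencies it factors as two copies of $\Ac_I$ around the direct sum of the operators $\Ac_{Q^+}(\Cv\otimes\Sc)\Ac_{Q^-}^{\mathsf T}$, up to signs and the constant $\beta^2/4$. So it is $O(\beta^2|I|^{1/2}\ell^{1/2})$. Both bounds sum to $O(\epsilon_I^2)$.

\emph{The other even flattenings.} Each vertex now has one input and one output. Let $\Omega$ and $\Omega'$ be the phases of the upper and lower vertex. Let $I=[s,s']$ and $G=G_{|I|}(\Omega')$. We use the identity
\begin{multline}\label{eq:ord}
\iint_{s<t'<t<s'}e^{i\Omega t+i\Omega't'}dt'dt=\int_Ie^{i(\Omega+\Omega')t}G\,dt\\
-E_I(\Omega)e^{i\Omega's}G+\frac1{|I|}\int_IE_{[t',s']}(\Omega)e^{i\Omega't'}G\,dt' .
\end{multline}
The last two terms are averages of products of two vertices whose time factors are bounded by $C|G_{|I|}|$. Orient both vertices as odd. By Lemma \ref{lem:three}, these terms are $O(\epsilon_I^2)$.

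For the first term fix $t$. Let $\theta_0,\theta_1$ be the free legs of the lower vertex, $\theta_2$ its $\Cv$-line and $\theta_3$ its $\Sc$-line. The contribution of $\theta_3$ to $\Omega+\Omega'$ cancels, and this line has weight $\pm i\omega_3$. The contribution of $\theta_2$ is $0$ or $2\omega_2$, and we absorb it in a bounded function $\phi(\theta_2)$. So the kernel is a sum of two terms, each bounded by $C\beta^2L^{-1}|\omega_0\omega_1|^{1/2}|F(\theta_0,\theta_1)|$ with $F$ as in Lemma \ref{lem:pv}. In each term the sum of the four free frequencies is fixed. Schur's test and Lemma \ref{lem:pv} give the norm $O(\beta^2)$. Integrating over $t$ completes the proof of \eqref{eq:R}.

\subsubsection*{Step 4: the mean}
The mean is a multiplier. It is a sum of Wick pairings and a cumulant.

A pairing either contains two tadpoles or joins the two vertices by three lines. In the first case, \eqref{eq:tad} gives the bound $C\sum_j2^j\beta^2\min(\ell,1)^2\lesssim\epsilon_I^2$. In the second case we use \eqref{eq:ord}. Its last two terms are bounded as before. For the first term we sum $|F|$ over $\theta_1$ by Lemma \ref{lem:pv}.

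We claim that
\begin{equation}\label{eq:cumj}
\text{the cumulant part of generation $j$ has norm }O(2^{-cj}\epsilon_I^2).
\end{equation}
It suffices to bound its symbols. So we put normalized plane waves $e_\theta,e_{\theta'}$ in the matrix legs, with $\theta+\theta'\in\{0,\pi\}$. This leaves a tensor $K$ with four legs.

Suppose that both matrix legs belong to the upper vertex. It becomes the tadpole $V_{Q^+}[e_\theta\otimes e_{\theta'}]$, of norm $O(\beta L^{-1}\min(\ell,1))$. By Lemmas \ref{lem:cum} and \ref{lem:dyad}(i), $|\cum(K)|\lesssim L\|K\|_\od\lesssim2^{-cj}\epsilon_I^2$.

Otherwise each vertex carries a pair of fields. Split both pairs with $\rho=2^{-j/4}$. If one of them is parallel, use the first bound of Lemma \ref{lem:cum} for each $Q$ and each frequency of the joining leg. The Cauchy--Schwarz inequality and Proposition \ref{prop:vertex}(ii) then give $O(2^j\rho^c\beta^2\ell)$.

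If both pairs are transversal, fix the frequency of the joining leg. The corresponding part of $K$ is $\Ac_I^{\mathsf T}\otimes\Ac_I^{\mathsf T}$ applied to a function of $(t,t')$ that has norm $O(\beta^2/L)$ on $\bigcup_QQ^+\times Q^-$ and vanishes elsewhere. Its Hilbert--Schmidt norm is $O(\beta^2L^{-1}\rho^{-1}2^{j/2}\ell)$. The $L$ parts have disjoint Fourier supports, so
\[
\sqrt L\,\|K\|_\HS\lesssim\rho^{-1}2^{-j/2}\epsilon_I^2=2^{-j/4}\epsilon_I^2 .
\]
The second bound of Lemma \ref{lem:cum} gives \eqref{eq:cumj}. This proves Proposition \ref{prop:key}.\qed

\subsection{Proof of Proposition \ref{prop:iter}}
Consider sequences $f=(f_m)_{0\le m\le M}$ of fields with $\deg f_m\le2m+1$. They form a finite-dimensional space, with norm $\sum_m2^m|f_m|_m$. Extend $\Nc_I$ and $\Mc_I$ to this space as products of power series, raising the order by one and two respectively and discarding orders above $M$. Extend them further to pairs $(f,h)$ by the product rule, with $h$ regarded as a tangent vector at $f$. We write $\|\cdot\|$ for the sum of the norms of $f$ and $h$. By Proposition \ref{prop:key}, the extended maps have norms $O(\be_I)$ and $O(\be_I^2)$.

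The pair $y=((b_m),(Z_mg'))$ is a smooth solution of $\dot y=\Nc_t(y)$ in this space, and $\|y(0)\|\le K_0$. For $I=[s,s']$ put
\[
\mathsf R_I=y(s')-y(s)-\Nc_I(y(s))-3\Mc_I(y(s)),\qquad\rho(t)=\sup_{I\subset[0,t]}\be_I^{-3}\|\mathsf R_I\| .
\]
For fixed $N$ we have $\mathsf R_I=O(|I|^3)$. So $\rho$ is continuous and tends to zero with $t$.

Bisect $I$ into $I_1$ and $I_2$. Write $y=y(s)$, and let $d$ be the increment of the solution over $I_1$. Since $\Mc_I(y)=\Mc_{I_1}(y)+\Mc_{I_2}(y)+\Nc_{I_2}(y,y,\Nc_{I_1}(y))$,
\begin{align*}
\mathsf R_I={}&\mathsf R_{I_1}+\mathsf R_{I_2}+3\Nc_{I_2}\big(y,y,d-\Nc_{I_1}(y)\big)+3\Nc_{I_2}(y,d,d)+\Nc_{I_2}(d)\\
&+3\big(\Mc_{I_2}(y+d)-\Mc_{I_2}(y)\big).
\end{align*}
Suppose that $\tau_0\le1$, that $\rho(t)\sqrt{\tau_0}\le1$, and that $\|y\|\le K_0+1$ on $[0,t]$. Then $\|d\|\lesssim_{K_0}\be_I$ and $\|d-\Nc_{I_1}(y)\|\lesssim_{K_0}\be_I^2$. Since $\be_{I_1}^3+\be_{I_2}^3=2^{-1/5}\be_I^3$, we obtain $\rho(t)\le2^{-1/5}\rho(t)+C_{K_0}$. Thus $\rho(t)\lesssim_{K_0}1$ and $\|y(t)-y(0)\|\lesssim_{K_0}\sqrt{\tau_0}$.

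For small $\tau_0$ these bounds improve the assumptions. By continuity they hold up to time $T$, with $\|y(t)-y(0)\|\le\frac14$. This gives the bounds on $b_m$ and $R_{I,m}$. It also gives the bound on $Z_m$, which is the derivative of $Z_mg'$ in $g'$. Finally, the terms of order above $M$ in $\Nc_I(u)$ and $\Mc_I(u)$ have total norm $O_{K_0}(2^{-M})$, which proves \eqref{eq:step}.\qed

\section{Molecules and Couples}\label{sec:mol}

In this section $N\to\infty$, and all times and intervals are fixed multiples of $\beta^{-2}$. Implicit constants may depend on the sequences under consideration. A sequence of multipliers is \emph{convergent} if it is bounded in operator norm, its diagonal symbol converges in $L^1$, and its antidiagonal symbol tends to zero in $L^1$. We use the same letter for the limiting symbol.

\subsection{Two vertices}
\begin{lemma}\label{lem:melon}
\begin{enumerate}[(i)]
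\item Join three legs of $V_I$ to three legs of $V_{I'}$ through convergent multipliers $\phi_1,\phi_2,\phi_3$. The result is convergent, with limit $\frac\pi2\beta^2|I\cap I'|\int\Pi\,\phi_1\phi_2\phi_3\,d\mu$. Here $\phi_i$ is evaluated at $\pm\theta_i$, according to the direction of its line.
\item Leave one argument of $\Mc_I$ free, and join the other four in pairs through convergent multipliers. The result is convergent. If all these multipliers have the same real even limit $\nu$, then the sum over all choices of free argument and pairing has a limit with real part
\[
\frac{3\pi}2\beta^2|I|\,\varsigma(\theta_0)\int\varsigma(\theta_3)\,\Pi\,\nu(\theta_1)\nu(\theta_2)\,d\mu .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The estimates of Lemmas \ref{lem:three} and \ref{lem:pv}, \eqref{eq:tad} and \eqref{eq:ord} show that these operators are bounded. They also show that the operators are small, up to $O(T/L)$, when one of the bounded multipliers is small in $L^1$. We may therefore assume that the multipliers are diagonal and that their symbols are fixed trigonometric polynomials. Sums can be replaced by integrals with error $O(T/L)$. It then suffices to prove convergence for each $\theta_0\notin\pi\Z$.

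In (i) the time factor is $E_I(\Omega)\overline{E_{I'}(\Omega)}$, whose integral over $\Omega$ is $2\pi|I\cap I'|$. So \eqref{eq:approx} applies.

In (ii), consider first the six terms in which the vertices are joined by three lines. Here $\Omega'=-\Omega$, and the weight is $\frac{\beta^2}4\varsigma(\theta_0)\varsigma(\theta_3)\Pi$. The last two terms of \eqref{eq:ord} converge by \eqref{eq:approx}. For the first term, \eqref{eq:poisson} shows that the integral over $\theta_2$ converges whenever $\Delta\ne0$, and that it is dominated by $C|\Delta|^{-1/2}$. So this term converges too. The real part of the time factor is $\frac12|E_I(\Omega)|^2$, which gives the stated formula.

The other terms contain two tadpoles. For diagonal $\phi$, the instantaneous tadpole $\Sc V_t[\phi]$ maps $f$ to $-\frac{i\beta e}2\omega e^{-2i\omega t}f(\cdot+\pi)$, where $e=L^{-1}\sum|\omega|\phi$ is real. Integrating in time, one finds for either position of the free argument the symbol $-\frac i8\beta^2|I|ee'\omega+O(\beta^2)$. Here $e'$ is the same sum for the second multiplier. The limit exists and is purely imaginary.
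\end{proof}

\subsection{General molecules}
A \emph{diagram} is a fixed connected network of vertices $V_I$, with two external legs and with convergent multipliers on its lines. Joining the external legs gives a $4$-regular multigraph, which we call its \emph{molecule}, following \cite{DH23}. A diagram is \emph{regular} if it can be reduced to a single line by repeatedly replacing two vertices joined by three lines with one line, where the intervals of the two vertices overlap in positive length.

\begin{proposition}\label{prop:diag}
Every diagram is a convergent multiplier. Its limit is zero unless it is regular.
\end{proposition}
\begin{proof}
We use induction on the number of vertices. Suppose that a nonempty proper subset of the vertices is left by exactly two legs. It is then a smaller diagram, and we absorb it in a line. If its limit is zero, so is the limit of the whole diagram, as the cases below show. All edge cuts of a $4$-regular graph are even. So we may assume that the molecule $\mathbb M$ is $4$-edge-connected.

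With one vertex the diagram is a tadpole, which is $O(\beta)$. With two vertices, Lemma \ref{lem:melon}(i) applies. Suppose that there are at least three. Then $\mathbb M$ has no loop and no cut vertex.

We use the following fact \cite{LEC}. Given an edge of a $2$-connected graph, one can order the vertices so that the ends of this edge are first and last, and every other vertex has an earlier and a later neighbour. Orienting the lines by such an order writes the diagram as a product of flattenings. Hence it is bounded. It remains to show that $L^{-1}\operatorname{tr}(\phi\cdot\text{diagram})\to0$, uniformly over multipliers with $\|\phi\|\le1$. This trace is the value of the closed network $\mathbb M$.

Fix a vertex $v$. We claim that the other vertices split into two connected sets $\mathbb A$ and $\mathbb B$, each joined to $v$ by two edges. Let $x_1,\dots,x_4$ be the other ends of the edges at $v$. If $\mathbb M-v$ contains two disjoint paths from $\{x_1,x_2\}$ to $\{x_3,x_4\}$, grow these paths into $\mathbb A$ and $\mathbb B$.

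Otherwise, by Menger's theorem, one vertex $v'$ meets all such paths. Consider any component of $\mathbb M-\{v,v'\}$. It has $a\le2$ edges to $v$ and $a'$ edges to $v'$. The cuts around the component, and around its union with $v'$, give $a+a'\ge4$ and $a+4-a'\ge4$. Hence $a=a'=2$. Take one such component as $\mathbb A$ and the rest of $\mathbb M-v$ as $\mathbb B$. This proves the claim.

Split the vertex $v$ as $V'+V''$. For $V''$, open an edge at $v$ and use an order that begins at $v$. Then $v$ is odd, and \eqref{eq:Vsplit} gives the bound $O(T^{-c})$.

For $V'$, the closed network is at most $C\|\mathbb A\|_\HS\|V'\|_\ev\|\mathbb B\|_\HS$, where $\mathbb A$ and $\mathbb B$ are regarded as tensors. Contracting the complement of $\mathbb A$ to a point leaves a $2$-connected graph. Order it with that point last. The first vertex has Hilbert--Schmidt norm $O(\sqrt L)$, and every later vertex of $\mathbb A$ acts as a bounded flattening. So $\|\mathbb A\|_\HS\lesssim\sqrt L$, and likewise for $\mathbb B$. By \eqref{eq:Vsplit}, the normalized trace is again $O(T^{-c})$.
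\end{proof}

\subsection{Fields of the past}
A \emph{tree before time $s$} is a sequence of fields built from $g$ by a fixed finite number of applications of convergent multipliers and of maps $\Nc_I$ with $I\subset[0,s]$. Put
\[
[f]=\limsup_{N\to\infty}\big(L^{-1}\E\|f\|^2\big)^{1/2}.
\]
By the Poincar\'e inequality, $[f]\lesssim\limsup|f|_m$.

\begin{definition}
A sequence of fields belongs to $\Fc_s$ if $|f|_m$ is bounded for some $m\le M+O(1)$, and $f$ can be approximated arbitrarily well in $[\,\cdot\,]$ by finite sums of trees before time $s$.
\end{definition}

Step 1 of Section \ref{sec:key} and Lemma \ref{lem:prod} give
\begin{equation}\label{eq:cont}
[\Nc_I(f_1,f_2,f_3)]\lesssim[f_3]\limsup|f_1|_m|f_2|_m .
\end{equation}
By approximating one argument at a time, we see that $\Fc_s$ is stable under $\Nc_I$ for $I\subset[0,s]$. It is also stable under convergent multipliers.

\begin{proposition}\label{prop:past}
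Covariances of elements of $\Fc_s$ are convergent. Let $I=[s,s']$ and let $f,f_i\in\Fc_s$. Denote by $\nu$ the limit of $\Cv(f,f)$, and put $\nu_i=\nu(\theta_i)$.
\begin{enumerate}[(i)]
\item $\Cv(\Nc_I(f_1,f_2,f_3),f_0)\to0$.
\item $\Cv(\Nc_I(f),\Nc_I(f))\to3\pi\beta^2|I|\int\Pi\,\nu_1\nu_2\nu_3\,d\mu$.
\item $\Mc_I(f_1,\dots,f_5)\in\Fc_{s'}$, and the limit of $\Cv(\Mc_I(f),f)$ has real part
\[
\frac{3\pi}2\beta^2|I|\,\nu_0\,\varsigma(\theta_0)\int\varsigma(\theta_3)\,\Pi\,\nu_1\nu_2\,d\mu .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
By Wick's theorem, the covariance of a couple of trees is a finite sum of diagrams. They are connected because each tree has an odd number of leaves. So convergence follows from Proposition \ref{prop:diag} and \eqref{eq:cov}.

For (i) and (ii), first let the arguments be trees, which may all be different. In (i), exactly one vertex has the interval $I$, and it overlaps no other. So no diagram is regular. In (ii), two vertices have the interval $I$, and each carries an external leg. In a regular diagram they must be removed together, at the last step. So the three trees attached to one of them are paired with the three trees attached to the other. Summing all diagrams with this structure gives six copies of Lemma \ref{lem:melon}(i), with the covariances of the trees on the lines.

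For general arguments, approximate one at a time, using \eqref{eq:cov} and \eqref{eq:cont}. The limit in (ii) is continuous under this operation, because the marginals of $\Pi\,d\mu\,d\theta_0$ are bounded by Lemma \ref{lem:kappa}.

For (iii), fix $j_0$. The generations $j<j_0$ of \eqref{eq:whit} belong to $\Fc_{s'}$. By (i), applied to $Q^+$, their covariance with $f$ tends to zero. The remaining generations sum to $\Mc^>=\sum_{Q\in\Dc_{j_0}}\Mc_Q$. Let $X_i$ be the random matrix obtained from $\Mc^>$ by leaving the $i$th argument free. The odd map
\[
\Theta=\Mc^>(f_1,\dots,f_5)-\sum_i(\E X_i)f_i
\]
has derivative $\sum_i(X_i-\E X_i)Df_i$. By the Poincar\'e inequality and Lemma \ref{lem:prod},
\[
\E\|\Theta\|^2\lesssim\sum_i\E\|X_i-\E X_i\|_\HS^2 .
\]
Apply the $L^2$ form of Lemma \ref{lem:dec} in the Hilbert--Schmidt norm. The term with four Gaussian legs is $O(\sqrt L\,2^{-cj_0})$ by Lemma \ref{lem:dyad}(ii). The terms with two Gaussian legs are $o(\sqrt L)$, by \eqref{eq:R} applied to each $Q$. Hence $[\Theta]\lesssim2^{-cj_0}$.

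By \eqref{eq:cumj}, $\E X_i$ equals its Wick pairings up to $O(2^{-cj_0})$. By Lemma \ref{lem:melon}(ii), applied to each $Q$, the pairings are convergent multipliers. When all $f_i=f$, the real part of their total limit is the one in that lemma, since $\sum_Q|Q|=|I|$. Letting $j_0\to\infty$ proves (iii).
\end{proof}

\section{The Remainder}\label{sec:rem}

\begin{proof}[Proof of Proposition \ref{prop:rem}]
Constants here may depend on $K_0$. Lemma \ref{lem:dec} with $d=1$ and Proposition \ref{prop:iter} give
\[
\|b_m(t)\|_{[M+1]}\lesssim2^{-m}\sqrt N,\qquad\|(U_tb_m(t))_x\|_{[M+1]}\lesssim2^{-m}\sqrt q .
\]
By $\|V_t\|_*\lesssim1$ and Lemma \ref{lem:prod}, the time derivatives of $b_m$, $U_tb_m$ and $Z_m$ are $O(2^{-m}N^2)$ in $\|\cdot\|_{[M+2]}$.

Divide $[0,T]$ into intervals of length about $N^{-3}$. Apply \eqref{eq:tail} to the values at the endpoints, and to the integral of the norm of the derivative over each interval. There are $O(N^6)$ exceptional events, each of probability at most $e^{-q/2}$. Let $\mathcal E$ be the complement of their union. On $\mathcal E$, for all $t\le T$ and $m\le M$,
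\[
\|b_m(t)\|\le2^{-m}N,\qquad\max_x|(U_tu(t))_x|\lesssim\sqrt q,\qquad\|Z_m(t)\|\le2^{-m-1}\quad(m\ge1).
\]
Put $Z=\sum_{m\le M}Z_m$. Then $\|Z-1\|\le\frac12$. The errors $\dot u-\Nc_t(u)$ and $\dot Z-3\Nc_t(u,u,Z\,\cdot\,)$ consist of terms of order above $M$. So they are $O(N^3M^32^{-M})=O(N^{-20})$.

Write the solution of \eqref{eq:b} as $b=u+Zy$, with $y(0)=0$. The linear terms cancel up to the second error. As long as $\|y\|\le1$,
\[
\|\dot y\|\lesssim N^{-20}+N\|y\|^2 .
\]
Since $T\le N$, a continuity argument shows that the solution exists on $[0,T]$ and that $\|y\|\lesssim N^{-19}$. Finally, $|w_x|\lesssim\sqrt q$, which is below $(\log N)^3$ for large $N$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Part (i) is contained in Proposition \ref{prop:rem}. We have $\|u(t)\|_{L^q}\le e^{o(\log^2N)}$, as in the proof of Lemma \ref{lem:prod}. So the same proposition gives
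\[
\E\big[\mathbf 1_{\mathcal E}|b(t,\theta)|^2\big]=\E|u(t,\theta)|^2+o(1),
\]
uniformly in $t$ and $\theta$. The right side is bounded, by \eqref{eq:cov} and Proposition \ref{prop:iter}. It therefore suffices to study $u$.

\subsection{Existence of the limit}
We claim that $b_m(t)\in\Fc_t$ for each fixed $m$ and each $t=\beta^{-2}\tau$, $\tau\le\tau_0$. This is clear for $m=0$. For $m\ge1$, divide $[0,t]$ into $J$ equal intervals and sum the part of \eqref{eq:step} of degree $2m+1$. The terms containing $\Nc_I$ and $\Mc_I$ involve only earlier iterates. They belong to $\Fc_t$ by induction and Proposition \ref{prop:past}(iii). The remainders sum to $O(J^{-1/5})$ in $|\cdot|_m$. Letting $J\to\infty$ proves the claim.

Since $|b_m|_m\le2^{-m-2}$, it follows that $u(t)\in\Fc_t$. Thus $\Cv(u(t),u(t))$ is convergent. Its limit $\nu(\tau)$ is a bounded, even, nonnegative function of $\theta$, and $\nu(0,\pi k)=\nin(k)$. By \eqref{eq:step} and Proposition \ref{prop:key}, the covariances are asymptotically equicontinuous in $\tau$. So the convergence in $L^1$ is uniform in $\tau$.

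\subsection{Identification of the limit}
Take the covariance of \eqref{eq:step} with itself, for $I=\beta^{-2}[\tau,\tau']$. By \eqref{eq:cov} and Proposition \ref{prop:key}, all terms other than those computed in Proposition \ref{prop:past} are $O(\be_I^3)+o(1)$ in operator norm. Letting $N\to\infty$, we obtain in $L^\infty$
\[
\nu(\tau')-\nu(\tau)=(\tau'-\tau)\,\mathcal Q(\nu(\tau))+O(|\tau'-\tau|^{6/5}),
\]
where
\[
\mathcal Q(\nu)(\theta_0)=3\pi\int\Pi\,\big(\nu_1\nu_2\nu_3+3\varsigma(\theta_0)\varsigma(\theta_3)\,\nu_0\nu_1\nu_2\big)\,d\mu .
\]
By Lemma \ref{lem:kappa}, $\mathcal Q$ is a bounded cubic map on $L^\infty$. Hence $\nu$ is the unique solution of $\partial_\tau\nu=\mathcal Q(\nu)$ in $C^1([0,\tau_0];L^\infty)$ with the given data.

It remains to rewrite $\mathcal Q$. Let $\theta_0=\pi k$ with $0<k<1$, and symmetrize the second term in $\theta_1,\theta_2,\theta_3$. Because $|\sin|$ is strictly subadditive away from its zeros, a resonance with $\Pi\ne0$ has two positive and two negative values $\omega_i$. There are three equal contributions, according to which of $\omega_1,\omega_2,\omega_3$ is positive. Take
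\[
(\theta_1,\theta_2,\theta_3)=(-\pi k_1,\ \pi k_2,\ -\pi k_3),\qquad k_i\in(0,1).
\]
The constraint $\sum\theta_i=\pi$ becomes $k_1-k_2+k_3-k=\pm1$. The symmetrized bracket becomes
\[
\nu_1\nu_2\nu_3-\nu_0\nu_2\nu_3+\nu_0\nu_1\nu_3-\nu_0\nu_1\nu_2,
\]
and $(2\pi)^{-2}d\theta_1d\theta_2=\frac14dk_1dk_2$. The constant is $3\pi\cdot3\cdot\frac14=4\pi\cdot\frac9{16}$, so $\mathcal Q=4\pi\K$. Therefore $n(\tau,k)=\nu(\tau/4\pi,\pi k)$ solves \eqref{eq:wke} on $[0,\delta]$. This proves (ii).

Finally, \eqref{eq:var} shows that $N^{-1}\sum_k\phi(k)|u(t,\pi k)|^2$ has variance $O(1/N)$. Together with (ii) and Proposition \ref{prop:rem}, this proves (iii).\qed

\end{document}
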